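\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{crllr}[thrm]{Corollary}
\newtheorem{hyp}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{rmrk}[thrm]{Remark}
\def\xR{\mathbb{R}}
\def\xN{\mathbb{N}}
\def\xC{\mathbb{C}}
\def\xF{\mathbb{F}}
\def\xO{\mathbb{O}}
\def\ii{\mathrm{i}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\title{\textbf{A rank criterion along rays for the null controllability of coupled hyperbolic--parabolic systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the null controllability of systems $\partial_tY=D(t)\Delta Y+A(t)Y+B(t)U$ on a bounded domain of any dimension when $D$ is not coercive. Such systems may couple heat equations, waves of several speeds and non-diffusing components. Each scalar control acts in its own, possibly moving, region. For analytic coefficients and non-crossing speeds, null controllability is equivalent to two conditions. Each Laplace eigenmode must be controllable, and along each ray of geometric optics the controls met by the ray must satisfy a rank condition. The criterion also determines the regularity required of the initial data. For constant coefficients it applies to every well-posed system in which $D$ has no nonzero imaginary eigenvalue.
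\end{abstract}

\section{Introduction}

In finite dimension, the controllability of a linear system is decided by the rank conditions of Kalman \cite{KHN} and of Silverman and Meadows \cite{SM}. One would like similar criteria for systems of partial differential equations with fewer controls than equations. For parabolic systems such criteria do not depend on the position of the controls. For a single wave equation, on the contrary, position is all that matters \cite{BLR}. The purpose of this paper is to find the necessary and sufficient condition when both types of behaviour occur in the same system.

For coupled heat equations, Kalman and Silverman--Meadows conditions were obtained in \cite{ABDG1,ABDG2}. Distinct control regions were allowed in \cite{Olive}, and non-diagonalizable diffusion matrices in \cite{LZ19}. Recently, Agbo bidi, Liard and Lissy \cite{ALL} treated time-dependent diffusion, coupling and control matrices under a uniform spectral Silverman--Meadows condition. Their system, without its coercivity assumption, is the one we study.

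For coupled waves, Kalman conditions are known for a common speed \cite{LL} and for two speeds \cite{LN}, under the geometric control condition; see also \cite{LZ19}. Space-dependent couplings are considered in \cite{AL,DLL,CLW}. In particular, for waves of equal speed on a manifold without boundary, Cui, Laurent and Wang \cite{CLW} reduce observability to the controllability of an ordinary differential system along each geodesic.

For systems of mixed type, a general theory is available for parabolic--transport systems on the circle \cite{BKL,KL}. In higher dimension, the results we know of concern particular models. Lebeau and Zuazua \cite{LeZu} treated a thermoelastic system under the geometric control condition. Viscoelasticity \cite{CRZ} and heat equations with memory \cite{WZZ} require moving controls.

Our main result is a necessary and sufficient condition for general hyperbolic--parabolic systems built on the Dirichlet Laplacian. It holds in any dimension, with time-dependent coefficients, and with any number of controls acting in distinct moving regions. The algebraic and geometric conditions turn out not to be independent. A wave travelling along a ray is seen only by the controls whose regions it crosses, and these controls must satisfy a rank condition for the waves of that speed. No single region needs to meet every ray. The order at which this rank condition degenerates at high frequency gives the loss of derivatives.

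Section~\ref{sec:pres} states the result and Section~\ref{sec:proof} proves it. Section~\ref{sec:explicit} makes the criterion explicit for constant coefficients and for a common control region, and gives applications.

\section{Algebraic criteria for the controllability of coupled systems of mixed type}

\subsection{Presentation of the problem and main result}\label{sec:pres}

Let $T>0$. Let $\Omega\subset\xR^N$ be a smooth, bounded, connected open set whose boundary has no contact of infinite order with straight lines. We consider
\begin{equation}\label{eq:sys}
\partial_tY=D(t)\Delta Y+A(t)Y+\sum_{i=1}^m b_i(t)\,u_i(t,x),\qquad Y(0)=Y^0,
\end{equation}
where $\Delta$ is the Dirichlet Laplacian and
\[
A,D\in C^\infty([0,T];M_n(\xR)),\qquad B=(b_1,\dots,b_m)\in C^\infty([0,T];M_{n,m}(\xR)).
\]
The scalar control $u_i$ is supported in a relatively open subset $O_i$ of $(0,T)\times\overline\Omega$, whose section at each time $t\in(0,T)$ is nonempty. Fixed control regions correspond to $O_i=(0,T)\times\omega_i$. Functions are complex-valued. For real data, real controls are obtained by taking real parts.

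Let $(e_k)_{k\ge1}$ be an orthonormal basis of eigenfunctions of $-\Delta$, with eigenvalues $\lambda_k$, and let $\Lambda=\sqrt{-\Delta}$. For $s\in\xR$, let $\cH^s$ be the space of series $g=\sum g_ke_k$ with $\|g\|_s^2:=\sum\lambda_k^s|g_k|^2<\infty$. We write $\|\cdot\|=\|\cdot\|_0$ and $\cH^{-\infty}=\bigcup_s\cH^s$. System \eqref{eq:sys} is understood mode by mode. With $A_\lambda=A-\lambda D$, the $k$-th mode is the system $\dot y=A_{\lambda_k}y+Bv$. The adjoint equation is
\begin{equation}\label{eq:adj}
-\dot z=A_\lambda(t)^*z .
\end{equation}
As in \cite{ALL}, we introduce the Silverman--Meadows matrices
\[
B_0^\lambda=B,\qquad B^\lambda_{l+1}=\dot B^\lambda_l-A_\lambda B^\lambda_l,\qquad G_{\lambda,p}=\sum_{l=0}^pB_l^\lambda(B_l^\lambda)^* .
\]

\paragraph{Symbols.} We use the variable $\rho=\sqrt\lambda$ and fix an integer $q\ge1$. For $r\in\frac1q\mathbb Z$, let $S^r$ be the set of smooth functions $a(t,\rho)$, defined for $t\in[0,T]$ and large $\rho$, which have an asymptotic expansion
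\[
a(t,\rho)\sim\sum_{l\ge0}a^{(l)}(t)\,\rho^{r-l/q}\qquad(\rho\to\infty).
\]
The expansion is required to be uniform in $t$ and termwise differentiable in $(t,\rho)$ to all orders. These functions, scalar or matrix-valued, are called \emph{symbols}. By Borel's lemma, every such formal series is the expansion of a symbol. To define $a(t,\Lambda)$, we multiply $a$ by a smooth function of $\rho$ that vanishes on a large bounded set and equals $1$ near infinity. This choice affects only finitely many modes.

The following assumption replaces the coercivity of $D$.

\begin{hyp}[Hyperbolic--parabolic structure]\label{hyp:HP}
There is an invertible matrix symbol $P$, whose inverse is a symbol, such that
\[
M:=P^{-1}A_{\rho^2}P-P^{-1}\partial_tP\in
\begin{pmatrix}-\rho^2D_0(t)+S^{2-1/q}&S^1\\ S^1&\ii\rho\diag\bigl(c_1(t)I_{n_1},\dots,c_J(t)I_{n_J}\bigr)+S^0\end{pmatrix}.
\]
Here $D_0$ is a smooth $n_0\times n_0$ matrix with $D_0+D_0^*>0$. The \emph{speeds} $c_j$ are smooth and real, and $c_j(t)\ne c_l(t)$ for $j\neq l$ and $t\in[0,T]$. The cases $n_0=0$ and $J=0$ are allowed, and a speed may vanish.
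\end{hyp}

\begin{rmrk}\label{rem:ex}
Assumption~\ref{hyp:HP} holds in the following cases.
\begin{itemize}
\item The matrix $D(t)$ is coercive. Take $P=I_n$ and $J=0$.
\item The coupled waves $\partial_t^2y=\Gamma(t)^2\Delta y+A'(t)y+A''(t)\partial_ty$, where $A',A''$ are arbitrary matrices, $\Gamma$ is diagonal and positive, and any two diagonal entries of $\Gamma$ are identical or nowhere equal. Use the unknowns $\partial_ty\pm\ii\rho\Gamma y$.
\item The thermoelastic system $\partial_t^2y=c(t)^2\Delta y-\beta_1(t)\Delta\vartheta$, $\partial_t\vartheta=\Delta\vartheta-\beta_2(t)\partial_ty$, with $c>0$. Use the unknowns $\rho\vartheta$ and $\partial_ty\pm\ii\rho cy$.
\item Every well-posed system with constant coefficients such that $D$ has no nonzero imaginary eigenvalue (Lemma~\ref{lem:puiseux}).
\end{itemize}
\end{rmrk}

Under Assumption~\ref{hyp:HP}, Young's inequality gives $M+M^*\le CI_n$ for large $\rho$. Hence the resolvent of each mode is bounded by a power of $\lambda$ forward in time, and so is that of \eqref{eq:adj} backward in time. Thus \eqref{eq:sys} is well posed in the scale $(\cH^s)^n$, with a fixed loss of derivatives.

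\paragraph{Spaces of initial data.} Let $Q(\rho)$ be a time-independent $n\times n$ symbol whose inverse is a symbol. We assume that $Q$ is defined and invertible for all $\rho\ge\sqrt{\lambda_1}$, and we set, without any cutoff,
\[
X_Q=Q(\Lambda)L^2(\Omega)^n .
\]
For instance, $Q=\diag(\rho^{-s_1},\dots,\rho^{-s_n})$ gives $\cH^{s_1}\times\dots\times\cH^{s_n}$. Non-diagonal symbols describe compatibility conditions between the components. We say that \eqref{eq:sys} is \emph{null-controllable in $X_Q$ at time $T$} if there are compact sets $K_i\subset O_i$ such that every $Y^0\in X_Q$ is steered to $Y(T)=0$ by controls $u_i\in L^2$ supported in $K_i$. The use of compact supports removes the usual borderline case of rays grazing the control region.

\paragraph{Rays and amplitudes.} A \emph{ray} is the projection $\gamma:\xR\to\overline\Omega$ of a generalized bicharacteristic of $\partial_\sigma^2-\Delta$, parametrized by $\sigma$. It is a billiard trajectory of unit speed, which may glide along $\partial\Omega$. We set
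\[
\theta_j(t)=\int_0^tc_j,\qquad E_i(j,\gamma)=\bigl\{t\in(0,T):\ (t,\gamma(\theta_j(t)))\in O_i\bigr\}.
\]
Thus $E_i(j,\gamma)$ is the open set of times at which a point moving along $\gamma$ at speed $c_j$ lies in the $i$-th control region. An \emph{amplitude of speed $c_j$} is a $\xC^n$-valued symbol $a$ such that $e^{\ii\rho\theta_j(t)}a(t,\rho)$ solves \eqref{eq:adj}, with $\lambda=\rho^2$, for all large $\rho$. Lemma~\ref{lem:wkb} shows that amplitudes are parametrized by $n_j$ scalar symbols and that their expansions can be computed recursively.

\begin{hyp}[Rank condition along rays]\label{hyp:ray}
For every $j$, every ray $\gamma$ and every amplitude $a$ of speed $c_j$, the following implication holds as $\rho\to\infty$:
\[
\Bigl(b_i(t)^*a(t,\rho)=O(1)\ \text{ for all } i \text{ and all } t\in E_i(j,\gamma)\Bigr)
\ \Longrightarrow\ Q(\rho)^*a(0,\rho)=O(1).
\]
\end{hyp}

For smooth non-analytic coefficients we also use the condition of \cite{ALL} near the final time.

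\begin{hyp}[Uniform spectral Silverman--Meadows condition near $T$]\label{hyp:SM}
For every $T'<T$ there are $p\in\xN$ and a nontrivial closed interval in $(T',T)$ on which $G_{\lambda_k,p}(t)$ is invertible for all $k\ge1$.
\end{hyp}

\begin{thrm}\label{thm:main}
Suppose that Assumption~\ref{hyp:HP} holds, and that we are in one of the following cases:
\begin{enumerate}
\item[(a)] $A$, $B$ and $D$ are analytic on $[0,T]$;
\item[(b)] $n_0=0$;
\item[(c)] Assumption~\ref{hyp:SM} holds.
\end{enumerate}
Then System~\eqref{eq:sys} is null-controllable in $X_Q$ at time $T$ if and only if every mode $\dot y=A_{\lambda_k}y+Bv$ is controllable on $[0,T]$ and Assumption~\ref{hyp:ray} holds. The necessity of these two conditions requires only Assumption~\ref{hyp:HP}.
\end{thrm}

When $D$ is coercive, Assumption~\ref{hyp:ray} is empty and the hypothesis on the contacts of $\partial\Omega$ is not used. Taking $Q=I_n$, and for $T$ the right end of the interval of \cite[Assumption~2.1]{ALL}, we recover the main theorem of \cite{ALL}. Compared with \cite{LL,LN,LeZu}, the number of speeds, the coupling and the control regions are arbitrary, parabolic components are allowed, and the geometric and regularity conditions are necessary.

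\begin{rmrk}
The theorem does not cover crossing speeds, couplings that depend on $x$, or the first-order terms of \cite{BKL,KL}. It also excludes nonzero imaginary eigenvalues of $D$. These produce Schr\"odinger equations, for which conditions on rays are not necessary even in the scalar case.
\end{rmrk}

\begin{rmrk}
The proof has three steps. First, we average the observation against the phase $e^{-\ii\theta_j(t)\Lambda}$ over short time intervals. This isolates one speed and produces local observations of solutions of the \emph{scalar} wave equation, which we propagate and recombine ray by ray. Second, the parabolic part is observed in an arbitrarily weak norm, by the Lebeau--Robbiano method \cite{LR} in the form of \cite{Miller,ALL}. The weak norm makes the waves a compact perturbation, an idea we take from Lebeau and Zuazua \cite{LeZu}; see also \cite{BKL}. Third, the compact remainder is removed by a filter with finite propagation speed that cancels the low modes, in the spirit of Haraux's argument for Ingham inequalities \cite{Haraux}.
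\end{rmrk}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Assumption~\ref{hyp:HP} is in force throughout this section. The constants $C$ and the exponents $r$ may change from line to line.

By an \emph{adjoint solution} we mean a finite sum $Z(t)=\sum z_k(t)e_k$, where $z_k$ solves \eqref{eq:adj} with $\lambda=\lambda_k$. By the usual duality argument (see \cite[Section~2.3]{Coron}), null controllability in $X_Q$ with controls supported in the sets $K_i$ is equivalent to
\begin{equation}\label{eq:obs}
\|Q(\Lambda)^*Z(0)\|\le C\sum_{i=1}^m\|b_i^*Z\|_{L^2(K_i)}\qquad\text{for all adjoint solutions } Z.
\end{equation}

We first split the solutions of \eqref{eq:adj} at high frequency.

\begin{lmm}\label{lem:wkb}
There exist $\rho_1,\alpha>0$, symbols $a_j$ of size $n\times n_j$ and, for each $\rho\ge\rho_1$, a space $\mathcal P_\rho$ of solutions of \eqref{eq:adj} with $\lambda=\rho^2$, such that the following holds for $\rho\geq\rho_1$.
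\begin{enumerate}
\item[(i)] The columns of $e^{\ii\rho\theta_j}a_j$ solve \eqref{eq:adj}, and $|v|\le C\rho^r|a_j(t,\rho)v|$ for all $t$ and all $v\in\xC^{n_j}$. Every amplitude of speed $c_j$ has the same expansion as $a_jv$ for some time-independent symbol $v$.
\item[(ii)] Every solution of \eqref{eq:adj} can be written uniquely as $z^P+\sum_je^{\ii\rho\theta_j}a_jf_j$, with $z^P\in\mathcal P_\rho$ and $f_j\in\xC^{n_j}$.
\item[(iii)] If $z\in\mathcal P_\rho$ and $t\le t'$, then $|z(t)|\le C\rho^re^{-\alpha\rho^2(t'-t)}|z(t')|$.
\end{enumerate}
\end{lmm}

\begin{proof}
The unknown $w=P^*z$ solves $-\dot w=M^*w$. Since $P^{\pm1}$ are symbols, it suffices to treat this equation.

The function $w=e^{\ii\rho\theta_j}a$ is a solution if and only if
\begin{equation}\label{eq:amp}
\partial_ta+\ii\rho c_ja+M^*a=0.
\end{equation}
Let $\eta$ be the block of $a$ corresponding to $c_j$, and let $\rho^{-1}\xi$ collect the other blocks. After division of its first $n_0$ rows by $\rho$, equation \eqref{eq:amp} reads
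\[
L_0(t)\xi=L_1(t)\eta+\mathcal R_1,\qquad \dot\eta=L_2(t)\xi+L_3(t)\eta+\mathcal R_2,
\]
where $\mathcal R_1,\mathcal R_2$ are linear in $(\xi,\dot\xi,\eta)$ with coefficients in $S^{-1/q}$. The matrix $L_0$ is block triangular, with diagonal blocks $-D_0^*$ and $\ii(c_j-c_l)I_{n_l}$, $l\ne j$. It is therefore invertible. At each order in $\rho^{-1/q}$ we obtain a linear differential equation for the coefficient of $\eta$, and then the coefficient of $\xi$. Hence there is exactly one formal solution for each formal value of $\eta(T)$.

Take the matrix solution with $\eta(T)=I_{n_j}$, and a symbol $\tilde a$ with this expansion. It solves \eqref{eq:amp} up to an error $h$ which is $O(\rho^{-\infty})$ with all its derivatives. Let $d$ solve
\[
\partial_td+\ii\rho c_jd+M^*d=-h,\qquad d(T)=0.
\]
The backward resolvent of this equation is bounded, so $d=O(\rho^{-\infty})$. Differentiating the equation gives the same bound for all derivatives of $d$. Thus $a_j=\tilde a+d$ is a symbol and an exact solution. The leading coefficient of its $j$-th block is invertible for all $t$, and its other blocks are $O(\rho^{-1})$. Together with the uniqueness of formal solutions, this proves (i).

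Write $w=(w_0,w')$, with $w_0\in\xC^{n_0}$. For some $\alpha>0$ and all large $\rho$,
\[
\tfrac12\tfrac{d}{dt}|w_0|^2\ge2\alpha\rho^2|w_0|^2-C\rho|w_0||w'|,\qquad
\tfrac12\tfrac{d}{dt}|w'|^2\le C\rho|w_0||w'|+C|w'|^2 .
\]
For large $\rho$, the derivative of $|w_0|^2-|w'|^2$ is thus positive wherever $|w_0|=|w'|\neq0$. Let $\mathcal P_\rho$ be the $n_0$-dimensional space of solutions with $w'(0)=0$. They satisfy $|w'|\le|w_0|$ on $[0,T]$, hence $\frac{d}{dt}|w_0|^2\ge2\alpha\rho^2|w_0|^2$. This gives (iii).

Finally, $w=\sum e^{\ii\rho\theta_j}a_jf_j$ satisfies $|w_0|\le C\rho^{-1}|f|$ and $|w'|\ge|f|/C$. For large $\rho$ these solutions form a space of dimension $n-n_0$ which meets $\mathcal P_\rho$ only at $0$. This gives (ii).
\end{proof}

Increasing $\rho_1$, we may assume that the cutoff used to define $a_j(t,\Lambda)$ equals $1$ for $\rho\ge\rho_1$. An adjoint solution whose frequencies $\sqrt{\lambda_k}$ are at least $\rho_1$ then splits as
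\begin{equation}\label{eq:split}
Z=Z^P+Z^H,\qquad Z^H(t)=\sum_{j=1}^Je^{\ii\theta_j(t)\Lambda}a_j(t,\Lambda)f_j .
\end{equation}
The modes of $Z^P$ lie in the spaces $\mathcal P_\rho$, and $f=(f_1,\dots,f_J)$ is a finite sum of eigenfunctions with vector coefficients.

We now recall what we need about the scalar wave equation. Under our hypothesis on $\partial\Omega$, each point of the compressed characteristic set lies on a unique generalized bicharacteristic, and the resulting flow is continuous \cite{MS}, \cite[Section~24.3]{Hor}. So the set of rays is compact for locally uniform convergence, and the rays with $\gamma(0)\in\Omega$ are dense in it.

The theorem of Melrose and Sj\"ostrand states the following. If a solution of the Dirichlet wave equation is microlocally $C^\infty$ (respectively $H^s$) at one point of a generalized bicharacteristic, then it is so at all its points. See \cite{MS}, \cite[Theorem~24.5.3]{Hor}, and \cite[Theorem~3.3]{BLR} for the Sobolev form. We apply it to the half-waves $u(\sigma)=e^{\ii\sigma\Lambda}g$, $g\in\cH^{-\infty}$, viewed as distributions in $\sigma\in\xR$ with values in $H^1_0(\Omega)$.

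\begin{lmm}\label{lem:MS}
To each ray $\gamma$ one can attach a linear space $\mathcal L_\gamma\subset\cH^{-\infty}$ in such a way that the following holds.
\begin{enumerate}
\item[(i)] We have $\bigcap_\gamma\mathcal L_\gamma=L^2(\Omega)$, and $h(\Lambda)\mathcal L_\gamma\subset\mathcal L_\gamma$ for every time-independent $h\in S^0$.
\item[(ii)] If $e^{\ii\sigma\Lambda}g$ is $L^2$ in a neighbourhood, in $\xR\times\overline\Omega$, of some point $(\sigma_0,\gamma(\sigma_0))$, then $g\in\mathcal L_\gamma$.
\item[(iii)] If $\gamma(0)\in\Omega$ and $\kappa>0$, there is $g\in L^2(\Omega)\setminus\cH^\kappa$ such that $e^{\ii\sigma\Lambda}g$ is smooth, up to the boundary, outside the graph of $\gamma$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $\tau$ be the variable dual to $\sigma$. Let $\mathcal L_\gamma$ be the set of $g$ such that $u=e^{\ii\sigma\Lambda}g$ is microlocally $L^2$ on the bicharacteristic with $\tau>0$ that lies over $\gamma$. The propagation theorem gives (ii).

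A half-wave is microlocally smooth outside the union of these bicharacteristics. So if $g$ belongs to every $\mathcal L_\gamma$, then $u\in L^2((0,1)\times\Omega)$, that is, $g\in L^2(\Omega)$. Moreover $h(\Lambda)u=h(D_\sigma)u$, and $h(D_\sigma)$ is a tangential pseudodifferential operator of order $0$ near the characteristic set, where $\tau\ne0$. This gives (i).

For (iii), choose $g\in L^2\setminus H^\kappa$, compactly supported in $\Omega$, whose wavefront set is the single half-line over $\gamma(0)$ that corresponds to $\gamma$. For small $|\sigma|$, the wave $\cos(\sigma\Lambda)g$ coincides with the solution in $\xR^N$. By the propagation theorem, its wavefront set consists of two bicharacteristics, one for each sign of $\tau$. The function $u$ is twice its part of positive frequency, and is singular only on the one with $\tau>0$.
\end{proof}

We also use finite propagation speed, as in \cite{CGT}. If $F$ is even and bounded, and its Fourier transform is supported in $[-\delta,\delta]$, then $F(\Lambda)$ is a superposition of the operators $\cos(\sigma\Lambda)$ with $|\sigma|\le\delta$. It therefore enlarges supports by at most $\delta$. Set $\Omega(x_0,\delta)=\{x\in\overline\Omega:|x-x_0|<\delta\}$.

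\begin{lmm}\label{lem:fps}
Let $\delta,\ell>0$ and $x_0\in\overline\Omega$. There is $C$ such that, for $|\sigma|\le2\delta$ and $g\in L^2(\Omega)$,
\[
\|e^{\ii\sigma\Lambda}g\|_{L^2(\Omega(x_0,\delta))}\le C\|g\|_{L^2(\Omega(x_0,4\delta))}+C\|g\|_{-\ell}.
\]
\end{lmm}

\begin{proof}
Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\sqrt{\lambda_1},\infty)$. Then $e^{\ii\sigma\Lambda}=F(\Lambda)$ for the even function $F(\rho)=e^{\ii\sigma\rho}\chi(\rho)+e^{-\ii\sigma\rho}\chi(-\rho)$. Away from $\pm\sigma$, the Fourier transform $\widehat F$ is smooth and rapidly decreasing with all its derivatives. Hence $F=F_1+F_2$, where $\widehat F_1$ is supported in $[-3\delta,3\delta]$ and $F_2$ stays in a bounded set of the Schwartz space. The operators $F_1(\Lambda)$ and $F_2(\Lambda)$ give the two terms of the estimate.
\end{proof}

The next lemma is the main step. The remainder in it can be taken in an arbitrarily weak norm.

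\begin{lmm}\label{lem:hyp}
Suppose that Assumption~\ref{hyp:ray} holds. There are compact sets $K_i\subset O_i$ such that, for every $\ell>0$, there is $C$ for which every $Z^H$ as in \eqref{eq:split} satisfies
\begin{equation}\label{eq:hyp}
\sum_{j=1}^J\|Q(\Lambda)^*a_j(0,\Lambda)f_j\|\le C\sum_{i=1}^m\|b_i^*Z^H\|_{L^2(K_i)}+C\|f\|_{-\ell}.
\end{equation}
\end{lmm}

\begin{proof}
Fix $j$. A \emph{probe} $\nu$ consists of an index $i$, a point $(\sigma_0,x_0)\in\xR\times\overline\Omega$, a number $\delta>0$ and a function $\psi\in C_c^\infty(0,T)$ such that
\[
K^\nu:=\supp\psi\times\overline{\Omega(x_0,4\delta)}\subset O_i,\qquad |\theta_j-\sigma_0|\le\delta\ \text{ on }\supp\psi .
\]
We attach to it a row symbol and an open set,
\[
\beta_\nu(\rho)=\int\psi(t)\,b_i(t)^*a_j(t,\rho)\,dt,\qquad \Sigma_\nu=(\sigma_0-\delta,\sigma_0+\delta)\times\Omega(x_0,\delta).
\]
We say that a ray $\gamma$ \emph{meets} $\nu$ if $|\gamma(\sigma_0)-x_0|<\delta$.

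\medskip
\emph{Step 1: an algebraic identity along each ray.} Let $\xO=\xC[[\rho^{-1/q}]]$ be the ring of expansions of bounded time-independent symbols, and let $\xF$ be its field of fractions. Fix a ray $\gamma$. Let $\mathcal M$ be the $\xO$-module generated by the expansions of the rows $\beta_\nu$ of all the probes met by $\gamma$. We claim that every row $\zeta$ of $Q^*a_j(0,\cdot)$ belongs to $\mathcal M$.

The ring $\xO$ is a principal ideal domain and $\mathcal M\subset\rho^r\xO^{n_j}$. So $\mathcal M$ has a finite $\xO$-basis, which we complete to an $\xF$-basis of the space of rows. Suppose that $\zeta\notin\mathcal M$. Then a suitable multiple of a vector of the dual basis is a column $v\in\xF^{n_j}$ with
\[
\mathcal Mv\subset\xO,\qquad \zeta v\notin\xO .
\]
Represent $v$ by a symbol, and consider the amplitude $a=a_jv$. Let $t_0\in E_i(j,\gamma)$. Take $\sigma_0=\theta_j(t_0)$, $x_0=\gamma(\sigma_0)$ and $\delta$ small. Every $\psi$ supported close enough to $t_0$ then defines a probe met by $\gamma$, so that $\int\psi\, b_i^*a\,dt=O(1)$. Hence the coefficients of the positive powers of $\rho$ in $b_i^*a$ vanish at $t_0$. Assumption~\ref{hyp:ray} gives $Q^*a(0,\cdot)=O(1)$, which contradicts $\zeta v\notin\xO$. This proves the claim.

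Consequently there are finitely many probes met by $\gamma$, and column symbols $h_\nu\in S^0$, such that
\begin{equation}\label{eq:bezout}
Q(\rho)^*a_j(0,\rho)=\sum_\nu h_\nu(\rho)\beta_\nu(\rho)+O(\rho^{-\infty}).
\end{equation}
These probes are also met by all rays close to $\gamma$. By compactness, there is a \emph{finite} family $\mathcal V$ of probes such that every ray satisfies an identity \eqref{eq:bezout} involving only probes of $\mathcal V$ that it meets.

\medskip
\emph{Step 2: propagation.} For $g\in(\cH^{-\ell})^{n_j}$, consider the scalar half-waves
\[
w_\nu[g](\sigma)=e^{\ii\sigma\Lambda}\beta_\nu(\Lambda)g .
\]
Let $\mathcal X$ be the Banach space of those $g$ for which $w_\nu[g]\in L^2(\Sigma_\nu)$ for all $\nu\in\mathcal V$, with the graph norm. Let $g\in\mathcal X$ and let $\gamma$ be a ray. By Lemma~\ref{lem:MS}(ii), $\beta_\nu(\Lambda)g\in\mathcal L_\gamma$ for every $\nu\in\mathcal V$ met by $\gamma$. By \eqref{eq:bezout} and Lemma~\ref{lem:MS}(i), the components of $Q(\Lambda)^*a_j(0,\Lambda)g$ belong to $\mathcal L_\gamma$. Since $\gamma$ is arbitrary, they belong to $L^2(\Omega)$. The closed graph theorem yields
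\begin{equation}\label{eq:cg}
\|Q(\Lambda)^*a_j(0,\Lambda)g\|\le C\sum_{\nu\in\mathcal V}\|w_\nu[g]\|_{L^2(\Sigma_\nu)}+C\|g\|_{-\ell},\qquad g\in\mathcal X .
\end{equation}

\medskip
\emph{Step 3: the half-waves are observed.} Let $\nu\in\mathcal V$ and $|\sigma-\sigma_0|<\delta$. By \eqref{eq:split},
\[
\int\psi(t)\,e^{\ii(\sigma-\theta_j(t))\Lambda}\,b_i^*Z^H(t)\,dt
=w_\nu[f_j](\sigma)+e^{\ii\sigma\Lambda}\sum_{l\ne j}\Bigl(\int\psi\,e^{\ii(\theta_l-\theta_j)\Lambda}\,b_i^*a_l(t,\Lambda)\,dt\Bigr)f_l .
\]
Since $c_l-c_j$ does not vanish, repeated integration by parts in $t$ shows that the multipliers in the last sum are $O(\rho^{-\infty})$. On $\supp\psi$ we have $|\sigma-\theta_j(t)|\le2\delta$. Also $\|Z^H(t)\|_{-\ell-r}\le C\|f\|_{-\ell}$. Lemma~\ref{lem:fps} therefore gives
\[
\|w_\nu[f_j]\|_{L^2(\Sigma_\nu)}\le C\|b_i^*Z^H\|_{L^2(K^\nu)}+C\|f\|_{-\ell}.
\]
Insert this in \eqref{eq:cg} and sum over $j$. We obtain \eqref{eq:hyp}, where $K_i$ is the union of the finitely many sets $K^\nu$ of index $i$. These sets do not depend on $\ell$.
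\end{proof}

We turn to the parabolic part. Solutions of \eqref{eq:adj} satisfy $\partial_t^l(B^*z)=(B_l^\lambda)^*z$. Wherever $G_{\lambda,p}$ is invertible, we thus have
\begin{equation}\label{eq:SMid}
z=\sum_{l=0}^pG_{\lambda,p}^{-1}B_l^\lambda\,\partial_t^l(B^*z).
\end{equation}
The following facts come from \cite{ALL}. We recall their short proofs, which do not use coercivity.

\begin{lmm}\label{lem:gram}
\begin{enumerate}
\item[(i)] Suppose that $\det G_{\lambda,p}(t)$ does not vanish identically for $\lambda\in\xR$ and $t$ in a nontrivial interval. Then, on a nontrivial closed subinterval, $\det G_{\lambda,p}(t)\ge1/C$ for all $\lambda\ge C$.
\item[(ii)] Suppose that $A,B,D$ are analytic and that every mode is controllable on $[0,T]$. Then there is $p$ such that every nontrivial interval contains a nontrivial closed interval on which $G_{\lambda_k,p}$ is invertible for all $k$.
\end{enumerate}
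\end{lmm}

\begin{proof}
The determinant is a nonnegative polynomial in $\lambda$. Consider its highest coefficient that is not identically zero on the interval. For (i), take a closed subinterval on which this coefficient does not vanish.

For (ii), fix $\bar t$. For each $k$, some $G_{\lambda_k,p_k}(\bar t)$ is invertible. Otherwise, for a nonzero solution $z$, the analytic function $B^*z$ would vanish to infinite order at $\bar t$, and the mode would not be controllable. The polynomial $\det G_{\lambda,p_1}(\bar t)$ has finitely many roots and $G_{\lambda,p}$ increases with $p$, so one $p$ serves for all $k$. By analyticity, each function $\det G_{\lambda_k,p}$ has finitely many zeros. Apply (i), and shrink the subinterval to avoid the zeros for the finitely many $\lambda_k<C$.
\end{proof}

\begin{lmm}\label{lem:par}
Suppose that $\det G_{\lambda,p}\ge1/C$ on $[t_2,t_3]$ for $\lambda\ge\rho_1^2$. Let $\omega_i\Subset\Omega$ be open balls and let $\mathcal C_i=(t_2,t_3)\times\omega_i$. For every $s\in\xN$, there is $C$ such that every $Z^P$ as in \eqref{eq:split} satisfies
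\[
\|Z^P(t_2)\|\le C\mathcal N,\qquad \mathcal N:=\sum_{i=1}^m\|b_i^*Z^P\|_{H^{-s}(\mathcal C_i)} .
\]
\end{lmm}

\begin{proof}
Let $[t,t+\varepsilon]\subset[t_2,t_3]$ with $0<\varepsilon\le1$, and set $I=[t+\varepsilon/4,t+\varepsilon/2]$. Let $\Phi$ be the resolvent of \eqref{eq:adj}. Choose $\psi\in C_c^\infty(I)$ of integral one, with $|\psi^{(l)}|\le C_l\varepsilon^{-l-1}$. Every solution satisfies
\[
z(t)=\int\psi(t')\Phi(t,t')z(t')\,dt'.
\]
Insert \eqref{eq:SMid} and integrate by parts. The derivatives in $t'\ge t$ of $\Phi(t,t')$, of $G_{\lambda,p}^{-1}$ and of $B_l^\lambda$ are bounded by powers of $\rho$. Hence
\begin{equation}\label{eq:mode}
|z(t)|\le C\varepsilon^{-r}\rho^r\|B^*z\|_{L^2(I)},\qquad\rho\ge\rho_1 .
\end{equation}

Fix balls $\omega_i'\Subset\omega_i$ and set $\mathcal O=\sum_i\|b_i^*Z^P\|_{L^2(I\times\omega'_i)}$. The spectral inequality \cite{LR,JL,LeZu} states that $\|g\|\le Ce^{CR}\|g\|_{L^2(\omega_i')}$ if $g$ has frequencies at most $R$. Apply \eqref{eq:mode} and this inequality to the frequencies of $Z^P$ up to $R\ge1$. By Lemma~\ref{lem:wkb}(iii), the norm of the remaining part on $[t,t+\varepsilon/2]$ is at most $C\varepsilon^{-r}e^{-\alpha R^2\varepsilon/4}\|Z^P(t+\varepsilon)\|$. We obtain
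\begin{equation}\label{eq:LR}
\|Z^P(t)\|\le C\varepsilon^{-r}e^{CR}\bigl(\mathcal O+e^{-\alpha R^2\varepsilon/4}\|Z^P(t+\varepsilon)\|\bigr).
\end{equation}

Let $\chi\ge0$ be a cutoff equal to $1$ on $I\times\omega_i'$ and supported in $(t,t+3\varepsilon/4)\times\omega_i$, with derivatives of order $l$ bounded by $C_l\varepsilon^{-l}$. Lemma~\ref{lem:wkb}(iii) and equation \eqref{eq:adj} give $\|\chi b_i^*Z^P\|_{H^s}\le C\varepsilon^{-r}\|Z^P(t+\varepsilon)\|$. Pairing $b_i^*Z^P$ with $\chi b_i^*Z^P$, we find $\mathcal O^2\le C\varepsilon^{-r}\mathcal N\|Z^P(t+\varepsilon)\|$. Therefore
\[
\mathcal O\le C\varepsilon^{-r}\bigl(e^{\alpha R^2\varepsilon/4}\mathcal N+e^{-\alpha R^2\varepsilon/4}\|Z^P(t+\varepsilon)\|\bigr).
\]
Insert this in \eqref{eq:LR} and take $R=L/\varepsilon$ with $L\ge1$. The factor $C\varepsilon^{-r}e^{CR}$ is at most $e^{C'L/\varepsilon}$, with $C'$ independent of $L$. Fix $L$ such that $\alpha L^2/4\ge C'L+1$. Then, with $C_1$ independent of $t$ and $\varepsilon$,
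\[
\|Z^P(t)\|\le e^{C_1/\varepsilon}\mathcal N+e^{-1/\varepsilon}\|Z^P(t+\varepsilon)\|.
\]

Set $\phi(\varepsilon)=e^{-(C_1+1)/\varepsilon}$ and $\kappa=(C_1+1)/(C_1+2)$. The last inequality reads
\[
\phi(\varepsilon)\|Z^P(t)\|-\phi(\kappa\varepsilon)\|Z^P(t+\varepsilon)\|\le e^{-1/\varepsilon}\mathcal N .
\]
Apply it on consecutive intervals of lengths $\kappa^l\varepsilon_0$, $l\ge0$, starting at $t_2$, where $\varepsilon_0=(1-\kappa)\min(1,t_3-t_2)$. The left-hand sides telescope, $Z^P$ is bounded, and the right-hand sides are summable. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}: sufficiency]
By Lemma~\ref{lem:gram}(ii), case (a) reduces to case (c). We treat case (c) first.

\medskip
\emph{Step 1: solutions without low frequencies.} Let $K_i$ be the sets of Lemma~\ref{lem:hyp}. Choose $0<t_1<t_2<t_3<T$ and balls $\omega_i\Subset\Omega$ with the following properties:
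\begin{itemize}
\item every $K_i$ is contained in $\{t\le t_1\}$;
\item on $[t_1,t_3]$, $G_{\lambda_k,p}$ is invertible for all $k$, and $\det G_{\lambda,p}\ge1/C$ for $\lambda\ge\rho_1^2$;
\item $[t_1,t_3]\times\overline{\omega_i}\subset O_i$ for every $i$.
\end{itemize}
This is possible, after increasing $\rho_1$, by Assumption~\ref{hyp:SM}, by Lemma~\ref{lem:gram}(i), and because the sections of the open sets $O_i$ are nonempty. Add $[t_2,t_3]\times\overline{\omega_i}$ to $K_i$ to obtain a compact set $K_i'\subset O_i$. For $Z$ as in \eqref{eq:split}, set
\[
\mathcal E(Z)=\|Z^P(t_2)\|+\sum_j\|Q(\Lambda)^*a_j(0,\Lambda)f_j\| .
\]
By Lemma~\ref{lem:wkb}(i), we can fix $\ell$ such that $\|f\|_{1-\ell}\le C\mathcal E(Z)$.

Functions of $H_0^s(\mathcal C_i)$, extended by zero, belong to $L^2(t_2,t_3;\cH^s)$. For $s$ large we therefore have $\|b_i^*Z^H\|_{H^{-s}(\mathcal C_i)}\le C\|f\|_{-\ell}$. Since $Z^P=Z-Z^H$, Lemma~\ref{lem:par} gives
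\[
\|Z^P(t_2)\|\le C\sum_i\|b_i^*Z\|_{L^2(K_i')}+C\|f\|_{-\ell}.
\]
By Lemma~\ref{lem:wkb}(iii), $\|b_i^*Z^P\|_{L^2(K_i)}\le C\|Z^P(t_2)\|$. Writing $Z^H=Z-Z^P$ in \eqref{eq:hyp}, we deduce
\[
\mathcal E(Z)\le C\sum_i\|b_i^*Z\|_{L^2(K'_i)}+C\|f\|_{-\ell}.
\]
If all frequencies of $Z$ exceed $R$, then $\|f\|_{-\ell}\le CR^{-1}\mathcal E(Z)$. We can thus fix $R\ge\rho_1$ such that
\begin{equation}\label{eq:high}
\mathcal E(Z)\le C\sum_i\|b_i^*Z\|_{L^2(K'_i)}\qquad\text{if all frequencies of $Z$ exceed }R.
\end{equation}

\medskip
\emph{Step 2: filtering.} Let $Z=Z_{\le R}+Z_{>R}$ now be an arbitrary adjoint solution, split at the frequency $R$. For $\delta>0$, set
\[
F_0(\rho)=\int_0^1(1-\sigma)^2\cos(\delta\sigma\rho)\,d\sigma=\frac{2(\delta\rho-\sin\delta\rho)}{(\delta\rho)^3},
\qquad
F(\rho)=\prod_{\lambda_k\le R^2}\bigl[(\rho^2-\lambda_k)F_0(\rho)\bigr].
\]
The function $F$ is bounded and vanishes at the frequencies $\sqrt{\lambda_k}\le R$. It is bounded below by a positive constant at all the other frequencies. If $k_0$ is the number of factors, then $F(\Lambda)$ enlarges supports by at most $k_0\delta$. For small $\delta$, there are thus compact sets $K_i''\subset O_i$ such that
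\[
\|F(\Lambda)b_i^*Z\|_{L^2(K_i')}\le C\|b_i^*Z\|_{L^2(K''_i)}.
\]
Applying \eqref{eq:high} to the adjoint solution $F(\Lambda)Z$, we obtain
\begin{equation}\label{eq:high2}
\mathcal E(Z_{>R})\le C\sum_i\|b_i^*Z\|_{L^2(K''_i)} .
\end{equation}

\medskip
\emph{Step 3: the low frequencies.} Suppose that $b_i^*Z_{\le R}$ vanishes on $O_i\cap\{t<t_2\}$ for all $i$. Finite sums of eigenfunctions are analytic in $\Omega$, and the sections of $O_i$ are nonempty. So $B^*z_k=0$ on $(0,t_2)$ whenever $\lambda_k\le R^2$. Identity \eqref{eq:SMid} on $(t_1,t_2)$ then gives $Z_{\le R}=0$.

The solutions $Z_{\le R}$ form a finite-dimensional space. Hence there are finitely many indices $i_l$ and functions $\varphi_l\in C_c^\infty\bigl(O_{i_l}\cap((0,t_2)\times\Omega)\bigr)$ such that
\[
\|Z_{\le R}(0)\|\le C\sum_l|\langle b_{i_l}^*Z_{\le R},\varphi_l\rangle|
\le C\sum_l|\langle b_{i_l}^*Z,\varphi_l\rangle|+C\mathcal E(Z_{>R}).
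\]
In the last inequality we used that $\|Z_{>R}(t)\|_{-r}\le C\mathcal E(Z_{>R})$ for $t\le t_2$. Finally, $\|Q(\Lambda)^*Z_{>R}(0)\|\le C\mathcal E(Z_{>R})$, by Lemma~\ref{lem:wkb}(iii) and because $t_2>0$. Together with \eqref{eq:high2}, this proves \eqref{eq:obs} for suitable compact sets.

\medskip
In case (b) we have $Z^P=0$, so Step 1 follows from Lemma~\ref{lem:hyp} alone, with $K_i'=K_i$. Step 2 is unchanged. In Step 3 we replace $t_2$ by $T$. The equality $B^*z_k=0$ on $(0,T)$ implies $z_k=0$ because the $k$-th mode is controllable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}: necessity]
Assume \eqref{eq:obs}. Applying it to $Z=z(t)e_k$ shows that $B^*z\equiv0$ implies $z=0$. So every mode is controllable.

Suppose that Assumption~\ref{hyp:ray} fails for some $j$, $\gamma$ and $a$. Then $|Q^*a(0,\rho)|\ge\rho^{1/q}/C$ for large $\rho$. The coefficients of the positive powers of $\rho$ in $b_i^*a$ vanish on $E_i(j,\gamma)$, so $b_i^*a$ is uniformly bounded there. Since $K_i$ is a compact subset of $O_i$, we can choose a ray $\gamma'$, with $\gamma'(0)\in\Omega$, so close to $\gamma$ that
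\begin{equation}\label{eq:near}
(t,\gamma'(\theta_j(t)))\in K_i\ \Longrightarrow\ t\in E_i(j,\gamma).
\end{equation}
Let $g\in L^2(\Omega)\setminus\cH^{1/q}$ be given by Lemma~\ref{lem:MS}(iii) for $\gamma'$, and let $u(\sigma)=e^{\ii\sigma\Lambda}g$. Take $\chi\in C_c^\infty(\xR)$ equal to $1$ near $0$, and consider the adjoint solutions
\[
Z_\varepsilon(t)=e^{\ii\theta_j(t)\Lambda}a(t,\Lambda)\chi(\varepsilon\Lambda)g .
\]
Then $\|Q(\Lambda)^*Z_\varepsilon(0)\|\to\infty$ as $\varepsilon\to0$. We show that $b_i^*Z_\varepsilon$ stays bounded in $L^2$ near each point $(t_0,x_0)\in K_i$, which contradicts \eqref{eq:obs}.

If $x_0=\gamma'(\theta_j(t_0))$, then $t_0\in E_i(j,\gamma)$ by \eqref{eq:near}. Hence $\|b_i^*Z_\varepsilon(t)\|\le C\|g\|$ for $t$ near $t_0$.

Otherwise, $u$ is smooth near $(\theta_j(t_0),x_0)$. We have
\[
b_i^*Z_\varepsilon(t)=\bigl(h_{t,\varepsilon}(D_\sigma)u\bigr)(\theta_j(t)),\qquad h_{t,\varepsilon}(\tau)=b_i(t)^*a(t,\tau)\chi(\varepsilon\tau),
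\]
where $h_{t,\varepsilon}$ is extended by zero for $\tau\le0$. These multipliers satisfy symbol estimates of a fixed order, uniformly in $t$ and $\varepsilon$. Their convolution kernels in $\sigma$ are thus bounded distributions of a fixed order, and are uniformly rapidly decreasing away from $\sigma=0$. Since $u$ is bounded from $\xR$ to $L^2(\Omega)$ and smooth near $(\theta_j(t_0),x_0)$, the required bound follows.
\end{proof}

\subsection{Explicit forms of Assumption~\ref{hyp:ray}}\label{sec:explicit}

Suppose first that $A$, $B$ and $D$ are constant. Well-posedness with a finite loss of derivatives is expressed by Petrovskii's condition
\begin{equation}\label{eq:petro}
\sup\bigl\{\operatorname{Re}\mu:\ \mu\text{ is an eigenvalue of }A-\lambda D,\ \lambda\ge1\bigr\}<\infty .
\end{equation}
For large $\lambda$, the eigenvalues of $A_\lambda$ are convergent Puiseux series $\mu(\lambda)$, which we call \emph{branches}.

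\begin{lmm}\label{lem:puiseux}
Assume \eqref{eq:petro}, and that $D$ has no nonzero imaginary eigenvalue. Then each branch has one of the forms
\[
\mu=-d\lambda+o(\lambda)\ \text{ with }\operatorname{Re}d>0,\qquad\qquad \mu=\ii c\sqrt\lambda+O(1)\ \text{ with } c\in\xR .
\]
Assumption~\ref{hyp:HP} holds, and the speeds are the numbers $c$ that occur.
\end{lmm}

\begin{proof}
The limit $d$ of $-\mu/\lambda$ is an eigenvalue of $D$, and $\operatorname{Re}d\ge0$ by \eqref{eq:petro}. So either $\operatorname{Re}d>0$ or $d=0$. In the second case, write $\mu=\sum_{\kappa<1}\mu_\kappa\lambda^\kappa$ with $\kappa\in\frac1q\mathbb Z$. The $q$ conjugate series $\sum\mu_\kappa e^{2\pi\ii l\kappa}\lambda^\kappa$, $0\le l<q$, are also branches. Their sum contains only integer powers and is therefore $O(1)$. Their real parts are bounded above, hence bounded. Thus $\mu_\kappa e^{2\pi\ii l\kappa}\in\ii\xR$ for all $l$ and all $\kappa\in(0,1)$. This forces $\mu_{1/2}\in\ii\xR$, and $\mu_\kappa=0$ for the other $\kappa\in(0,1)$.

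The field of convergent Puiseux series is algebraically closed. Take for $P$ a matrix that puts $A_\lambda$ in Jordan form over this field, with the blocks grouped according to their type and speed.
\end{proof}

Let $V_c\subset\xF^n$ be the sum of the generalized eigenspaces of $A_{\rho^2}^*$ for the eigenvalues $\overline\mu$, where $\mu$ runs over the branches of speed $c$. For a ray $\gamma$, let
\[
\mathcal I(c,\gamma)=\bigl\{i:\ (t,\gamma(ct))\in O_i\text{ for some }t\in(0,T)\bigr\}
\]
be the set of controls met at speed $c$. For a set of indices $\mathcal I$, let $B_{\mathcal I}=(b_i)_{i\in\mathcal I}$.

\begin{crllr}\label{cor:const}
Under the assumptions of Lemma~\ref{lem:puiseux}, System~\eqref{eq:sys} is null-controllable at time $T$ in $(\cH^s)^n$ for some $s$ if and only if both of the following conditions hold:
\begin{enumerate}
\item[(i)] $\rank\,[B,A_{\lambda_k}B,\dots,A_{\lambda_k}^{n-1}B]=n$ for all $k\ge1$;
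\item[(ii)] for every branch $\mu=\ii c\sqrt\lambda+O(1)$ and every ray $\gamma$,
\[
\rank\bigl[\mu(\lambda)I_n-A_\lambda,\ B_{\mathcal I(c,\gamma)}\bigr]=n\qquad\text{for all large }\lambda .
\]
\end{enumerate}
More precisely, it is null-controllable in $X_Q$ if and only if (i) holds and, for all $c$, $\gamma$ and $v\in V_c$,
\begin{equation}\label{eq:quant}
\Bigl(b_i^*(A_{\rho^2}^*+\ii c\rho)^lv=O(1)\ \text{ for } i\in\mathcal I(c,\gamma),\ 0\le l<n\Bigr)\ \Longrightarrow\ Q^*v=O(1).
\end{equation}
\end{crllr}

\begin{proof}
Condition (i) is Kalman's condition for the modes. Let $L_c$ be the restriction of $A_{\rho^2}^*+\ii c\rho$ to $V_c$. In a Jordan basis its entries are bounded symbols. By Lemma~\ref{lem:wkb}(i), the expansions of the amplitudes of speed $c$ are the series $a=e^{-tL_c}v$ with $v\in V_c$. Their coefficients are analytic in $t$. So $b_i^*a=O(1)$ on a nonempty open set of times if and only if $b_i^*L_c^lv=O(1)$ for all $l$. By the Cayley--Hamilton theorem, it is enough to take $l<n$. Thus Assumption~\ref{hyp:ray} is \eqref{eq:quant}, and Theorem~\ref{thm:main}(a) gives the second assertion.

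Only finitely many pairs $(c,\mathcal I)$ occur. Hence \eqref{eq:quant} holds with $Q=\rho^{-s}I_n$ for some $s$ if and only if, for each pair, the map $v\mapsto(B_{\mathcal I}^*L_c^lv)_{l<n}$ is injective on $V_c$. Its kernel is invariant under $L_c$. So it is injective exactly when no eigenvector of $L_c$ is annihilated by $B_{\mathcal I}^*$, which is (ii).
\end{proof}

\begin{rmrk}
Consider two waves and three controls,
\[
\partial_t^2y_1-\Delta y_1=u_1+u_3,\qquad \partial_t^2y_2-\Delta y_2=u_2+u_3,\qquad O_i=(0,T)\times\omega_i .
\]
The speeds are $\pm1$. A vector of $V_{\pm1}$ is determined by its components $v_1,v_2$ dual to $\partial_ty_1,\partial_ty_2$. The three controls see $v_1$, $v_2$ and $v_1+v_2$. By \eqref{eq:quant}, the system is null-controllable in the energy space if and only if every arc of ray of length $T$ meets \emph{at least two} of the three regions. The pair may depend on the ray. So the criterion does not split into a Kalman condition and a geometric control condition for each region, or for their union.
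\end{rmrk}

A zero speed leads to a condition on moving regions. Chaves-Silva, Rosier and Zuazua \cite{CRZ} proved the null controllability of the following viscoelastic equation when the region is carried by a flow, sweeps the domain, and has a complement with prescribed connectivity properties. The sweeping condition alone is in fact necessary and sufficient.

\begin{crllr}\label{cor:visco}
Consider $\partial_t^2y-\Delta y-\Delta\partial_ty=u$, with $u$ supported in a set $O$ as in Section~\ref{sec:pres}. This equation is null-controllable in $\cH^2\times L^2(\Omega)$ at time $T$ if and only if, for every $x\in\overline\Omega$, there is $t\in(0,T)$ with $(t,x)\in O$.
\end{crllr}

\begin{proof}
For $Y=(y,\partial_ty)$ we have $A_\lambda=\bigl(\begin{smallmatrix}0&1\\-\lambda&-\lambda\end{smallmatrix}\bigr)$ and $B=(0,1)^T$. Kalman's condition holds for all $\lambda$. One branch is $-\lambda+O(1)$. The other is $\mu=-1+o(1)$ and has speed $0$. The space $V_0$ is spanned by $v=(-\rho^2/\mu,1)^T$, and $B^*v=1$. With $Q=\diag(\rho^{-2},1)$, condition \eqref{eq:quant} holds if and only if $\mathcal I(0,\gamma)\neq\emptyset$ for every ray. As $\gamma(0)$ is an arbitrary point of $\overline\Omega$, this is the stated condition.
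\end{proof}

Finally, we return to time-dependent coefficients and suppose that all controls act in the same region. The algebraic and geometric conditions then separate, and the minimal control time is explicit. For a relatively open set $\omega\subsetneq\overline\Omega$, let $L(\omega)\in[0,\infty]$ be the supremum of the lengths of the closed arcs of rays that avoid $\omega$. By compactness, it is attained when it is finite.

\begin{crllr}\label{cor:common}
Let $A,B,D$ be analytic and satisfy Assumption~\ref{hyp:HP}. Let $O_i=(0,T)\times\omega$ for all $i$, and fix $\bar t\in[0,T]$. Then System~\eqref{eq:sys} is null-controllable at time $T$ in $(\cH^s)^n$ for some $s$ if and only if
\[
\rank\bigl[B_0^{\lambda_k}(\bar t),B_1^{\lambda_k}(\bar t),\dots\bigr]=n\ \text{ for all }k,
\qquad\text{and}\qquad
\max_{[0,T]}\theta_j-\min_{[0,T]}\theta_j>L(\omega)\ \text{ for all } j.
\]
\end{crllr}

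\begin{proof}
By analyticity, the first condition is equivalent to the controllability of every mode. The second means that the set $E(j,\gamma)=E_i(j,\gamma)$, which does not depend on $i$, is never empty. If it is empty for some $j$ and $\gamma$, then a column of $a_j$ multiplied by a large power of $\rho$ violates Assumption~\ref{hyp:ray}, whatever $Q$ is.

Conversely, suppose that both conditions hold. Let $a=a_jv$ be an amplitude such that $B^*a=O(1)$ on $E(j,\gamma)$. By Lemma~\ref{lem:gram}, this set contains an interval on which $\det G_{\lambda,p}\ge1/C$ for large $\lambda$, with $p$ independent of $\gamma$. Identity \eqref{eq:SMid}, applied to $e^{\ii\rho\theta_j}a$, gives $a=O(\rho^r)$ on that interval, with $r$ depending only on $n$ and $p$. By Lemma~\ref{lem:wkb}(i), $a(0,\cdot)=O(\rho^s)$ for an integer $s$ independent of $\gamma$ and $a$. Assumption~\ref{hyp:ray} thus holds with $Q=\rho^{-s}I_n$, and Theorem~\ref{thm:main} applies.
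\end{proof}

\footnotesize
\begin{thebibliography}{99}
\bibitem{ALL} K. Agbo bidi, T. Liard and P. Lissy. A Silverman--Meadows-type criterion for the null controllability of time-dependent coupled heat equations with non-diagonalizable diffusion matrices. arXiv:2611.12336, 2026.
\bibitem{AL} F. Alabau-Boussouira and M. L\'eautaud. Indirect controllability of locally coupled wave-type systems and applications. \emph{J. Math. Pures Appl.} 99 (2013).
\bibitem{ABDG1} F. Ammar-Khodja, A. Benabdallah, C. Dupaix and M. Gonz\'alez-Burgos. A generalization of the Kalman rank condition for time-dependent coupled linear parabolic systems. \emph{Differ. Equ. Appl.} 1 (2009).
\bibitem{ABDG2} F. Ammar-Khodja, A. Benabdallah, C. Dupaix and M. Gonz\'alez-Burgos. A Kalman rank condition for the localized distributed controllability of a class of linear parabolic systems. \emph{J. Evol. Equ.} 9 (2009).
\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch. Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary. \emph{SIAM J. Control Optim.} 30 (1992).
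\bibitem{BKL} K. Beauchard, A. Koenig and K. Le Balc'h. Null-controllability of linear parabolic-transport systems. \emph{J. \'Ec. polytech. Math.} 7 (2020).
\bibitem{CRZ} F. W. Chaves-Silva, L. Rosier and E. Zuazua. Null controllability of a system of viscoelasticity with a moving control. \emph{J. Math. Pures Appl.} 101 (2014).
\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor. Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. \emph{J. Differential Geom.} 17 (1982).
\bibitem{Coron} J.-M. Coron. \emph{Control and Nonlinearity}. American Mathematical Society, 2007.
\bibitem{CLW} Y. Cui, C. Laurent and Z. Wang. On the observability inequality of coupled wave equations: the case without boundary. \emph{ESAIM Control Optim. Calc. Var.} 26 (2020).
\bibitem{DLL} B. Dehman, J. Le Rousseau and M. L\'eautaud. Controllability of two coupled wave equations on a compact manifold. \emph{Arch. Ration. Mech. Anal.} 211 (2014).
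\bibitem{Haraux} A. Haraux. S\'eries lacunaires et contr\^ole semi-interne des vibrations d'une plaque rectangulaire. \emph{J. Math. Pures Appl.} 68 (1989).
\bibitem{Hor} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.
\bibitem{JL} D. Jerison and G. Lebeau. Nodal sets of sums of eigenfunctions. In \emph{Harmonic Analysis and Partial Differential Equations}, University of Chicago Press, 1999.
\bibitem{KHN} R. E. Kalman, Y. C. Ho and K. S. Narendra. Controllability of linear dynamical systems. \emph{Contributions to Differential Equations} 1 (1963).
\bibitem{KL} A. Koenig and P. Lissy. Null-controllability of underactuated linear parabolic-transport systems with constant coefficients. arXiv:2301.00471.
\bibitem{LR} G. Lebeau and L. Robbiano. Contr\^ole exact de l'\'equation de la chaleur. \emph{Comm. Partial Differential Equations} 20 (1995).
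\bibitem{LeZu} G. Lebeau and E. Zuazua. Null-controllability of a system of linear thermoelasticity. \emph{Arch. Ration. Mech. Anal.} 141 (1998).
\bibitem{LL} T. Liard and P. Lissy. A Kalman rank condition for the indirect controllability of coupled systems of linear operator groups. \emph{Math. Control Signals Systems} 29 (2017).
\bibitem{LN} P. Lissy and J. Niu. Controllability of a coupled wave system with a single control and different speeds. \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire}.
\bibitem{LZ19} P. Lissy and E. Zuazua. Internal observability for coupled systems of linear partial differential equations. \emph{SIAM J. Control Optim.} 57 (2019).
\bibitem{MS} R. B. Melrose and J. Sj\"ostrand. Singularities of boundary value problems I, II. \emph{Comm. Pure Appl. Math.} 31 (1978) and 35 (1982).
\bibitem{Miller} L. Miller. A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups. \emph{Discrete Contin. Dyn. Syst. Ser. B} 14 (2010).
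\bibitem{Olive} G. Olive. Null-controllability for some linear parabolic systems with controls acting on different parts of the domain and its boundary. \emph{Math. Control Signals Systems} 23 (2012).
\bibitem{SM} L. M. Silverman and H. E. Meadows. Controllability and observability in time-variable linear systems. \emph{SIAM J. Control} 5 (1967).
\bibitem{WZZ} G. Wang, Y. Zhang and E. Zuazua. Observability for heat equations with time-dependent analytic memory. \emph{Arch. Ration. Mech. Anal.} 248 (2024).
\end{thebibliography}

\end{document}
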